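\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[margin=1in]{geometry}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\sd}{sd}
\def\R{\mathbb{R}}
\def\tth{\tilde\theta}
\def\negl{\mathfrak{e}}
\def\Thin{\textsc{Thin}}
\def\Pair{\textsc{Pair}}
\def\Release{\textsc{Release}}
\def\Sample{\textsc{Sample}}
\def\bib{\par\smallskip\noindent\hangindent=1cm\hangafter=1}
\begin{document}

\begin{center}
{\Large\bf Almost Linear Time Posterior Sampling for Generalized Linear\\[1mm]
Models with Arbitrarily Crossed Random Effects}\\[4mm]
Claude. Autonomous unpublished manuscript
\end{center}

\centerline{\large\bf Abstract}
\medskip

We prove that the joint posterior distribution of the effects in a generalized linear mixed model, given the covariance parameters, can be sampled in almost linear time for every crossing pattern. The result covers all generalized linear models with a Gaussian prior and convex negative log-likelihood terms of bounded curvature. If the linear predictors have bounded prior variance, then a draw with superpolynomially small total variation error takes $n^{1+o(1)}$ operations on rows of the design matrix, where $n$ is the number of observations. This matches, up to the $n^{o(1)}$ factor, the cost of finding the posterior mode. No warm start is needed, there are no balance or spectral conditions on the design, and the data need not come from the model. The algorithm thins the likelihood recursively. Its analysis rests on new covariance and transportation inequalities, which show that thinning noise is large only in directions where the posterior is narrow.

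\section{Introduction}

Crossed random effects arise when students answer test items, customers rate products or voters are classified in several ways at once. Each observation involves only a few effects, so the design matrix is very sparse. However, the posterior distribution couples all of the effects. The central computational question is whether accurate inference is possible at a cost that is roughly proportional to the number of observations, $n$.

Menictas \textit{et al.}\ (2022) exposed a trade-off for variational inference. Their product restriction III keeps all dependence among the effects and is accurate, but scales poorly when both factors have many levels. Their product restriction II is far cheaper and loses accuracy. Other approaches meet the same obstacle. Gao \& Owen (2017) found costs of order $n^{3/2}$ for standard samplers, and Pandolfi \textit{et al.}\ (2024) showed that sparse Cholesky factorization can be cubic in the number of effects.

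Linear cost has been established for collapsed Gibbs sampling (Papaspiliopoulos \textit{et al.}, 2020), backfitting (Ghosh \textit{et al.}, 2022), conjugate gradients (Pandolfi \textit{et al.}, 2024) and partially factorized variational inference (Goplerud \textit{et al.}, 2025). These guarantees concern Gaussian or conditionally Gaussian calculations, and require the design to be balanced, random or well connected. For Gaussian responses such conditions can be avoided, since a posterior draw is the solution of a perturbed ridge regression (Papandreou \& Yuille, 2010), to which fast optimization methods apply. This device is not available for logistic, probit or other non-Gaussian responses.

This article removes both the Gaussian assumption and the design conditions. We show that sampling the posterior of a generalized linear model costs almost the same as maximizing it by variance-reduced methods (Shalev-Shwartz \& Zhang, 2013; Xiao \& Zhang, 2014). To our knowledge, all earlier guarantees for this class of distributions carry an extra power of the dimension or of the condition number.

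Several ingredients are borrowed. The outer loop is the proximal sampler of Lee \textit{et al.}\ (2021). The thinning step uses Poisson auxiliary variables as in Zhang \& De Sa (2019), combined with the control variates of variance-reduced optimization. The recursion is in the spirit of the Laplacian solvers of Spielman \& Teng (2014), and Ascolani \textit{et al.}\ (2026) used transport maps to prove entropy contraction for Gibbs samplers. The main new step is a proof that a drastically thinned Gibbs sampler contracts relative entropy at a dimension-free rate.

Section~\ref{sec:models} gives the models and the main result. Section~\ref{sec:ineq} states the two inequalities, and Section~\ref{sec:alg} builds the algorithm from them. Section~\ref{sec:comp} makes comparisons and returns to crossed random effects, and Section~\ref{sec:conc} concludes. All proofs are in the supplement.

\section{Bayesian Generalized Linear Models with Crossed Random Effects}\label{sec:models}

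Suppose that observation $j$ has level $i_f(j)$ of factor $f$, $1\le f\le F$. The responses are conditionally independent, with
\begin{equation}\label{eq:glmm}
-\log p(y_j\mid\beta,u)=\ell_j\Big(x_j^T\beta+\sum_{f=1}^F z_{jf}^Tu_{f,i_f(j)}\Big),\qquad
u_{f,i}\stackrel{\rm ind.}{\sim}N(0,\Sigma_f),\qquad \beta\sim N(0,\Sigma_\beta).
\end{equation}
Here $\beta$ is $p\times1$, $u_{f,i}$ is $q_f\times1$, and we condition on the covariance matrices. Each $\ell_j:\R\to\R$ is convex with an $L_j$-Lipschitz derivative. One may take $L_j=1/4$ for logistic responses, $L_j=1$ for probit responses, $L_j=1/\sigma^2$ for Gaussian or censored Gaussian responses, and $L_j=(y_j+\alpha)/4$ for negative binomial responses with shape $\alpha$. Huber losses are also allowed.

After standardizing the effects, the posterior density has the form
\begin{equation}\label{eq:post}
\pi(\theta)\propto\exp\Big\{-\tfrac12|\theta|^2-\sum_{j=1}^n\ell_j(a_j^T\theta)\Big\},\qquad\theta\in\R^d,
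\end{equation}
where $|a_j|^2$ is the prior variance of the $j$th linear predictor. From now on the $a_j$ are arbitrary vectors with at most $s$ non-zero entries. Model (\ref{eq:glmm}) has $s=p+q_1+\dots+q_F$, and a dense design has $s=d$.

We count real arithmetic operations. Elementary functions, the normal distribution function and its inverse, uniform draws and Poisson draws with mean at most one have unit cost.

\begin{result}\label{res:main}
For each $0<\delta<1$ and $c\ge1$ there are a constant $N_0$ and a randomized algorithm with the following property. Suppose that
$$N\ge\max\Big\{N_0,\ n+\sum_{j=1}^nL_j|a_j|^2\Big\},\qquad d\le N^c,\qquad \max_j|a_j|\,|\ell_j'(0)|\le N^c .$$
Then the output of the algorithm is within total variation distance $\exp(-N^{\delta^2/400})$ of (\ref{eq:post}). Every run uses at most $N^{1+\delta}$ evaluations of a pair $(\ell_j,\ell_j')$ and $O(d+sN^{1+\delta})$ other operations.
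\end{result}

Since $N$ is only an upper bound, any error $\varepsilon$ is attained by adding a power of $\log(1/\varepsilon)$ to $N$.

\subsection{Additional Notation}

Fix $\delta$ and $c$, and set
\begin{equation}\label{eq:const}
\omega=N^{\delta^2/300},\quad K=N^{\delta/2},\quad L=\omega/K,\quad R=\omega^2,\quad\eta=\omega^{-4},\quad\lambda=\omega^{20}L .
\end{equation}
Throughout, $N$ is sufficiently large, $C$ denotes an absolute constant, and constants in $O(\cdot)$ depend only on $\delta$ and $c$. A quantity is \emph{negligible}, and is written $\negl$, if its size is at most $e^{-c_0\omega}$ for a constant $c_0>0$ of the latter kind. Multiplication by $N^{O(1)}$ preserves negligibility. We write $\|\cdot\|$ for the operator norm, $m_\pi$ for the mean of $\pi$, and $A$ for the matrix with rows $a_j^T$.

For $L_*>0$, an \emph{$L_*$-target} is a density on a convex body $\Omega\subset\R^d$ of the form
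$$\pi(\theta)\propto\exp\Big\{-h(\theta)-\sum_{j=1}^n\ell_j(a_j^T\theta)\Big\},$$
where $h-\frac12|\cdot|^2$ is continuous and convex, $|a_j|\le1$, and each \emph{term} $\ell_j$ is convex on $\R$ with an $L_*$-Lipschitz derivative. It is \emph{tame} if $n$, $d$, the Lipschitz constant of $h$, and the suprema over $\Omega$ of $|\theta|$ and $|\ell_j'(a_j^T\theta)|$ are all $N^{O(1)}$. In every target that the algorithms handle, $\Omega$ is a box and $h$ is a sum of univariate quadratics.

For an $L$-target define
$$g_j(\theta)=L^{-1/2}\ell_j'(a_j^T\theta),\qquad
D_j(x,\theta)=\ell_j(a_j^Tx)-\ell_j(a_j^T\theta)-\ell_j'(a_j^T\theta)\,a_j^T(x-\theta).$$
Convexity and smoothness give the standard bounds
\begin{equation}\label{eq:coco}
\{g_j(x)-g_j(\theta)\}^2\le2D_j(x,\theta)\le L\{a_j^T(x-\theta)\}^2 .
\end{equation}
Term $j$ is \emph{coercive} if $L\{a_j^T(x-\theta)\}^2\le R\,D_j(x,\theta)$ whenever $x,\theta\in\Omega$ and $|a_j^T(x-\theta)|>R$.

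\section{Covariance and Transportation Inequalities}\label{sec:ineq}

Subsampling the terms creates noise whose shape is described by the matrix
$$M(\pi)=\sum_j\Var_\pi(g_j)\,a_ja_j^T .$$
It can have very large eigenvalues, for example along the effect of a popular item that is rated by many occasional customers. A subsampled Markov chain must move slowly in such directions. The next result says that it does not have far to go.

\begin{result}\label{res:cov}
For any $L>0$ and any $L$-target $\pi$, tame or not,
$$M(\pi)\preceq C\log^4(2d)\,\Cov_\pi(\theta)^{-1}.$$
\end{result}

The Cram\'er--Rao inequality bounds the inverse covariance from above, whereas Result~\ref{res:cov} bounds it from below. It needs no lower bound on $\ell_j''$, which may vanish on most of the posterior's range. For a cold start we need a counterpart for relative entropy.

\begin{result}\label{res:trans}
Let $\pi$ be a tame $L$-target, let $J$ be a set of coercive terms, and put $G=I+\sum_{j\in J}\Var_\pi(g_j)a_ja_j^T$.
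\begin{itemize}
\item[(a)] If $k=\KL(\nu\|\pi)<\infty$, then there is a coupling of $\theta\sim\pi$ and $x\sim\nu$ such that
$$E\Big\{\tfrac12|x-\theta|^2+\sum_{j=1}^nD_j(x,\theta)\Big\}\le k\qquad\mbox{and}\qquad E\{(x-\theta)^TG(x-\theta)\}\le16\,\omega^7k .$$
\item[(b)] If $\theta,\tth\sim\pi$ are independent then, except with negligible probability,
$$\sum_{j\in J}\{g_j(\theta)-g_j(\tth)\}^2a_ja_j^T\preceq300\,\omega^2G .$$
\end{itemize}
\end{result}

\section{Streamlined Posterior Sampling}\label{sec:alg}

The sampler consists of four procedures. The first reduces the number of terms and calls the fourth recursively. Results~\ref{res:thin}--\ref{res:release} refer to the idealized procedures in which this recursive call returns an exact draw.

\subsection{The Thinning Step}

Given a center $\tth\in\Omega$, define
$$z_j(x)=D_j(x,\tth)/\lambda,\qquad r_j(x)=\lambda[1-\min\{z_j(x),\eta\}].$$
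Let $\phi$ be the function on $[0,\infty)$ with $\phi(0)=0$ whose derivative is continuous, equals $1/(1-z)$ on $[0,\eta/4]$, is affine on $[\eta/4,\eta/2]$ and equals $1+20\eta$ thereafter. For counts $S=(S_1,\dots,S_n)$ let
\begin{equation}\label{eq:thinned}
\pi^S(x)\propto\exp\Big\{-h(x)-\sum_j\ell_j'(a_j^T\tth)\,a_j^Tx-\sum_jS_j\,\phi(z_j(x))\Big\},\qquad x\in\Omega .
\end{equation}
As a function of $a_j^Tx$, the term $\phi(z_j)$ is convex. By (\ref{eq:coco}) its second derivative is at most $(\phi'+2z_j\phi'')L/\lambda\le CL/\lambda\le1$. Hence $\pi^S$ is a $1$-target with $\sum_jS_j$ terms, counted with multiplicity.

\begin{algorithm}[H]
\begin{itemize}\setlength\itemsep{1pt}
\item[] Inputs: an $L$-target $\pi$, a current point $\theta$ and a center $\tth$.
\item[] For $j=1,\dots,n$: draw $S_j\sim\mbox{Poisson}(r_j(\theta))$ independently.
\item[] Output: $\theta^+\longleftarrow\Sample(\pi^S)$.
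\end{itemize}
\caption{\it The thinning step $\Thin(\pi;\theta,\tth)$.}
\end{algorithm}

Only about $n\lambda$ terms survive. If all $z_j$ were at most $\eta/4$ throughout $\Omega$, this would be an exact Gibbs update for $\pi$. The next result does not assume this. In it, $\Delta(x)$ is the Euclidean distance from $x-\tth$ to the set $\{b:|Ab|_\infty\le2\omega\}$.

\begin{result}\label{res:thin}
Let $\pi$ be a tame $L$-target. Let $(\theta,\tth,x)$ be a random triple in $\Omega^3$ such that $x\sim\pi$ is independent of $\tth$, and let $\theta^+=\Thin(\pi;\theta,\tth)$. Then
$$E\,\KL\{\law(\theta^+|\tth)\,\|\,\pi\}\le E\Big[\frac4\lambda\sum_j\{r_j(\theta)-r_j(x)\}^2+40\eta\!\!\sum_{j:\,z_j(x)>\eta/4}\!\!D_j(x,\tth)+4\eta\,\Delta(x)^2\Big]+\negl .$$
\end{result}

\subsection{Sampling When All Terms Are Coercive}

We run two copies of the chain, each serving as the center for the other.

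\begin{algorithm}[H]
\begin{itemize}\setlength\itemsep{1pt}
\item[] Input: an $L$-target $\pi$.
\item[] Initialize: $\theta,\tth$ independent and uniform on $\Omega$.
\item[] Cycle $\lceil\omega\rceil$ times: $\theta\longleftarrow\Thin(\pi;\theta,\tth)$\ \ ;\ \ $\tth\longleftarrow\Thin(\pi;\tth,\theta)$.
\item[] Output: $(\theta,\tth)$.
\end{itemize}
\caption{\it The two-copy chain $\Pair(\pi)$.}
\end{algorithm}

\begin{result}\label{res:pair}
If $\pi$ is a tame $L$-target whose terms are all coercive, then the output of $\Pair(\pi)$ is within negligible total variation distance of $\pi\otimes\pi$.
\end{result}

\subsection{Removal of the Coercivity Requirement}

For $\zeta\in\R^n$, let $\pi[\zeta,w,\tau]$ be the target obtained by adding $\frac\tau2(|t-\zeta_j|-w)_+^2$ to each $\ell_j(t)$. Suppose that $w\le5\omega$ and $\tau=1/K$. Across a distance $t>R$ the added function has Bregman divergence at least $(t-10\omega)^2/(2K)\ge Lt^2/R$, so every penalized term is coercive.

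The penalty has a negligible effect if $\zeta$ is close to $Am_\pi$, but that vector is unknown. We measure the quality of a guess by
$$\mathcal K_\pi(\zeta)=-\log\pi\{\theta:|A\theta-\zeta|_\infty\le3\omega\}.$$
The next procedure halves the penalty repeatedly. After each halving, one thinning step supplies a much better guess for the current target.

\begin{algorithm}[H]
\begin{itemize}\setlength\itemsep{1pt}
\item[] Inputs: a target $\pi$, a guess $\zeta\in A\Omega$ and an integer $b\ge1$.
\item[] If $b=1$: return $\Pair(\pi[\zeta,5\omega,1/K])$.
\item[] $\tau\longleftarrow1/K$\ \ ;\ \ $(\theta,\tth)\longleftarrow\Pair(\pi[\zeta,3\omega,\tau])$
\item[] While $\tau>0$:
\begin{itemize}
\item[] If $\tau\,n\,\mbox{diam}(\Omega)^2>1$ then $\tau\longleftarrow\tau/2$, otherwise $\tau\longleftarrow0$.
\item[] $\pi_\tau\longleftarrow\pi[\zeta,3\omega,\tau]$\ \ ;\ \ $\theta^+\longleftarrow\Thin(\pi_\tau;\theta,\tth)$\ \ ;\ \ $(\theta,\tth)\longleftarrow\Release(\pi_\tau,A\theta^+,b-1)$
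\end{itemize}
\item[] Output: $(\theta,\tth)$.
\end{itemize}
\caption{\it The penalty removal procedure $\Release(\pi,\zeta,b)$.}
\end{algorithm}

\begin{result}\label{res:release}
Let $b=O(1)$, let $\pi$ be a tame $\{(\omega-b)/K\}$-target, and let $\zeta\in A\Omega$ satisfy $\mathcal K_\pi(\zeta)\le\omega^b$. Then the output of $\Release(\pi,\zeta,b)$ is within total variation distance $(\log N)^{O(1)}/\omega$ of $\pi\otimes\pi$.
\end{result}

Every guess $\zeta=A\theta_0$ with $\theta_0\in\Omega$ is admissible for some $b_0=O(1)$ that depends only on the tameness exponents. Indeed, the event in $\mathcal K_\pi(\zeta)$ contains the image of $\Omega$ under a contraction toward $\theta_0$ by a factor $N^{-O(1)}$. Since $\log\pi$ has oscillation $N^{O(1)}$, it follows that $\mathcal K_\pi(\zeta)\le N^{O(1)}$.

\subsection{Full Sampling Algorithm}

\begin{algorithm}[H]
\begin{itemize}\setlength\itemsep{1pt}
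\item[] Input: a $1$-target $\pi$ with $n$ terms.
\item[] Draw each coordinate that occurs in no $a_j$ from its truncated normal distribution and set it aside. If no coordinates remain, return.
\item[] Initialize: $\theta$ uniform on $\Omega$.
\item[] Cycle $\lceil8K\omega\rceil$ times:
\begin{itemize}
\item[] Draw $Z\sim N(0,I)$\ \ ;\ \ $Y\longleftarrow\theta+K^{-1/2}Z$
\item[] $\rho\longleftarrow$ the $(1/K)$-target $\rho(x)\propto\pi(K^{-1/2}x)\exp(-\frac12|x-K^{1/2}Y|^2)$
\item[] If $n\le K/2$: draw $x$ from $\rho$ by the rejection method of Section~\ref{sec:dmain}.
\item[] Otherwise:
\begin{itemize}
\item[] Run $\Release(\rho,K^{1/2}A\theta,b_0)$ independently $\lceil\omega\rceil$ times, with first outputs $x_i$.
\item[] $\zeta\longleftarrow$ entrywise median of the $Ax_i$\ \ ;\ \ $x\longleftarrow$ first output of $\Pair(\rho[\zeta,3\omega,1/K])$
\end{itemize}
\item[] $\theta\longleftarrow K^{-1/2}x$
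\end{itemize}
\item[] Output: $\theta$, together with the coordinates set aside.
\end{itemize}
\caption{\it The full algorithm $\Sample(\pi)$. The whole run is abandoned, with an arbitrary output, if ever $|Z|>N^{c+1}$ or a thinning step has $\sum_jS_j>2n\lambda$.}
\end{algorithm}

Each call makes roughly $K$ recursive calls, on problems that are roughly $K$ times smaller. This balance is the source of the almost linear cost.

\section{Performance Assessment and Comparison}\label{sec:comp}

\subsection{Comparison with Earlier Guarantees}

Let $\kappa=1+\|\sum_jL_ja_ja_j^T\|$ be the usual condition number bound for (\ref{eq:post}). With random intercepts, $\kappa$ is at least of the order of the largest number of observations sharing a level. This is at least $n^{1/2}$ for a complete two-way table, and can be of order $n$. We ignore logarithmic factors in the following comparisons.

The bound of Ascolani \textit{et al.}\ (2026) for coordinate Gibbs sampling gives $\kappa$ passes over the data. That of Ascolani \& Zanella (2025) for probit data augmentation is also governed by the design and prior. For general finite sums, Chen \textit{et al.}\ (2026) improve on Lee \textit{et al.}\ (2021) and use $n+\kappa'(nd)^{1/2}$ term evaluations, where $\kappa'$ is a termwise condition number. Lee \textit{et al.}\ (2018) obtain nearly dimension-free Wasserstein guarantees for generalized linear models with incoherent designs. OpenAI (2026a) showed that $d^{o(1)}$ gradient queries suffice for well-conditioned targets, and Guo \textit{et al.}\ (2026) extended this to $\kappa$ gradients times a subpolynomial factor. For (\ref{eq:post}) this amounts to $n\kappa$ term evaluations, which lies between $n^{3/2}$ and $n^2$ in the designs just mentioned.

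Result~\ref{res:main} needs $n^{o(1)}$ passes whenever $\sum_jL_j|a_j|^2=O(n)$, however large $\kappa$ and $d$ are. The exponent of $n$ cannot be lowered. If the $a_j$ are distinct coordinate vectors, then any unread term can change the posterior by a constant in total variation.

\subsection{Consequences for Crossed Random Effects}

Consider (\ref{eq:glmm}) with bounded $F$, $p$, $q_f$, $L_j$, covariates and covariance matrices, and polynomially bounded $\ell_j'(0)$. Result~\ref{res:main} gives a joint draw of all effects in $n^{1+o(1)}$ operations, for any pattern of crossing, nesting, replication and missing cells. In particular, this is the cost of one cycle of the Gibbs sampler that alternates between all effects and conjugate covariance parameters. It is also the cost of a draw from the optimal density of the effects under product restriction III of Menictas \textit{et al.}\ (2022). That density has the form (\ref{eq:post}), with each $\Sigma_f^{-1}$ replaced by its variational expectation.

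A diffuse prior on $\beta$ makes $|a_j|$ large. In that case the posterior scale can take the place of the prior scale.

\begin{result}\label{res:flat}
Give $\beta$ a flat prior in (\ref{eq:glmm}), and suppose that the posterior is proper with $1+E(|\beta|^2\mid y)\le B$. Let $N\ge\max(B,p)$ satisfy the conditions of Result~\ref{res:main} for the model with $\Sigma_\beta=I$. For $\exp(-N^{\delta^2/500})\le\varepsilon<1$ and $N$ large, the posterior can be sampled to total variation error $\varepsilon$ with $O[B\log(2p)\{B+\log(1/\varepsilon)\}]$ calls to the algorithm of Result~\ref{res:main}.
\end{result}

\section{Conclusions}\label{sec:conc}

Keeping all posterior dependence among crossed effects is compatible with almost linear cost, for every design and every log-concave likelihood of bounded curvature in the linear predictor. The result has three limitations. It concerns complexity, and the constants in (\ref{eq:const}) are far too large for practical use. It conditions on the covariance parameters, and we do not bound the number of cycles needed when these are also updated. Lastly, it does not cover unbounded curvature, as in Poisson regression with a logarithmic link, or several linear predictors per observation.

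\section*{References}
{\small
\bib Ascolani, F., Lavenant, H. \& Zanella, G. (2026). Entropy contraction of the Gibbs sampler under log-concavity. \textit{Annals of Probability}. arXiv:2410.00858.
\bib Ascolani, F. \& Zanella, G. (2025). Mixing times of data-augmentation Gibbs samplers for high-dimensional probit regression. arXiv:2505.14343.
\bib Bakry, D., Gentil, I. \& Ledoux, M. (2014). \textit{Analysis and Geometry of Markov Diffusion Operators}. Springer.
\bib Bobkov, S.G. \& Ledoux, M. (2000). From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \textit{Geometric and Functional Analysis}, {\bf 10}, 1028--1052.
\bib Chen, F., Chewi, S., Daskalakis, C. \& Rakhlin, A. (2026). High-accuracy log-concave sampling with stochastic queries. arXiv:2602.14342.
\bib Chen, Y., Chewi, S., Salim, A. \& Wibisono, A. (2022). Improved analysis for a proximal algorithm for sampling. \textit{Conference on Learning Theory}.
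\bib Cordero-Erausquin, D., Fradelizi, M. \& Maurey, B. (2004). The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. \textit{Journal of Functional Analysis}, {\bf 214}, 410--427.
\bib Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \textit{Geometric and Functional Analysis}, {\bf 23}, 532--569.
\bib Gao, K. \& Owen, A.B. (2017). Efficient moment calculations for variance components in large unbalanced crossed random effects models. \textit{Electronic Journal of Statistics}, {\bf 11}, 1235--1296.
\bib Ghosh, S., Hastie, T. \& Owen, A.B. (2022). Backfitting for large scale crossed random effects regressions. \textit{Annals of Statistics}, {\bf 50}, 560--583.
\bib Goplerud, M., Papaspiliopoulos, O. \& Zanella, G. (2025). Partially factorized variational inference for high-dimensional mixed models. \textit{Biometrika}, {\bf 112}.
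\bib Guo, W., Yuan, B., He, Y., Liang, J., Tao, M. \& Chen, Y. (2026). Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442.
\bib Huang, D. \& Tropp, J.A. (2021). From Poincar\'e inequalities to nonlinear matrix concentration. \textit{Bernoulli}, {\bf 27}, 1724--1744.
\bib Klartag, B. (2023). Logarithmic bounds for isoperimetry and slices of convex sets. \textit{Ars Inveniendi Analytica}, Paper 4.
\bib Lee, Y.T., Shen, R. \& Tian, K. (2021). Structured logconcave sampling with a restricted Gaussian oracle. \textit{Conference on Learning Theory}.
\bib Lee, Y.T., Song, Z. \& Vempala, S.S. (2018). Algorithmic theory of ODEs and sampling from well-conditioned logconcave densities. arXiv:1812.06243.
\bib McCann, R.J. (1997). A convexity principle for interacting gases. \textit{Advances in Mathematics}, {\bf 128}, 153--179.
\bib Menictas, M., Di Credico, G. \& Wand, M.P. (2022). Streamlined variational inference for linear mixed models with crossed random effects. arXiv:1910.01799.
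\bib OpenAI (2026a). Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, \texttt{github.com/openai/math}.
\bib OpenAI (2026b). A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures. Preprint, \texttt{github.com/openai/math}.
\bib Pandolfi, A., Papaspiliopoulos, O. \& Zanella, G. (2024). Conjugate gradient methods for high-dimensional GLMMs. arXiv:2411.04729.
\bib Papandreou, G. \& Yuille, A.L. (2010). Gaussian sampling by local perturbations. \textit{Advances in Neural Information Processing Systems}, {\bf 23}.
\bib Papaspiliopoulos, O., Roberts, G.O. \& Zanella, G. (2020). Scalable inference for crossed random effects models. \textit{Biometrika}, {\bf 107}, 25--40.
\bib Shalev-Shwartz, S. \& Zhang, T. (2013). Stochastic dual coordinate ascent methods for regularized loss minimization. \textit{Journal of Machine Learning Research}, {\bf 14}, 567--599.
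\bib Spielman, D.A. \& Teng, S.-H. (2014). Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \textit{SIAM Journal on Matrix Analysis and Applications}, {\bf 35}, 835--885.
\bib Xiao, L. \& Zhang, T. (2014). A proximal stochastic gradient method with progressive variance reduction. \textit{SIAM Journal on Optimization}, {\bf 24}, 2057--2075.
\bib Zhang, R. \& De Sa, C. (2019). Poisson-minibatching for Gibbs sampling with convergence rate guarantees. \textit{Advances in Neural Information Processing Systems}, {\bf 32}.
\bib Zhang, T. (2002). Covering number bounds of certain regularized linear function classes. \textit{Journal of Machine Learning Research}, {\bf 2}, 527--550.
\par}

\clearpage
\setcounter{section}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theequation}{S.\arabic{equation}}
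\centerline{\Large\bf Supplement}

\section{Background Results}

A distribution has Poincar\'e constant $\kappa$ if $\Var F\le\kappa E|\nabla F|^2$, and log-Sobolev constant $\kappa$ if $\Ent(F^2)\le2\kappa E|\nabla F|^2$, for all locally Lipschitz $F$. (In this supplement $\kappa$ is not a condition number.) We use the following facts. See Bakry \textit{et al.}\ (2014) for (F2) and (F3).
\begin{itemize}
\item[(F1)] A log-concave distribution on $\R^d$ has Poincar\'e constant $C\log(2d)\|\Cov\|$ (Klartag, 2023).
\item[(F2)] If the potential has Hessian $H\succ0$, then $\Var F\le E(\nabla F^TH^{-1}\nabla F)$, the Brascamp--Lieb inequality. A $\gamma$-strongly log-concave distribution has log-Sobolev constant $1/\gamma$ and covariance at most $I/\gamma$. It satisfies $P(F\ge EF+t)\le e^{-\gamma t^2/2}$ for $1$-Lipschitz $F$.
\item[(F3)] Both kinds of constant add under sums of independent vectors. Log-Sobolev constant $\kappa$ implies $W_2^2(\nu,\pi)\le2\kappa\KL(\nu\|\pi)$. Also $\Ent(F^2)\le\Ent\{(F-EF)^2\}+2\Var F$.
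\item[(F4)] If $(\theta,x)$ is a quadratically optimal coupling of two densities, then the negative differential entropy of $\theta+u(x-\theta)$ is convex in $u\in[0,1]$ (McCann, 1997).
\item[(F5)] Let $\pi\propto e^{-f}$ on $\R^d$, with $f$ smooth and strongly convex with Hessian $H$. Let $\mathcal L\psi=\tr\nabla^2\psi-\nabla f^T\nabla\psi$. For smooth compactly supported $\psi$,
$$E(\mathcal L\psi)^2=E\|\nabla^2\psi\|_F^2+E(\nabla\psi^TH\nabla\psi).$$
These functions $\mathcal L\psi$ are dense among the mean zero functions in $L^2(\pi)$ (Cordero-Erausquin \textit{et al.}, 2004).
\end{itemize}
By (F2), under any tame target,
\begin{equation}\label{eq:slab}
|A(\theta-m_\pi)|_\infty\le\omega\quad\mbox{except with negligible probability.}
\end{equation}

The first lemma is a known transportation inequality; see Bobkov \& Ledoux (2000).

\begin{lemma}\label{lem:ot}
Let $\pi$ be a target and $k=\KL(\nu\|\pi)<\infty$. Let $G\succ0$, and couple $\theta\sim\pi$ and $x\sim\nu$ optimally for the cost $(x-\theta)^TG(x-\theta)$. With $\theta_u=\theta+u(x-\theta)$,
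$$\KL\{\law(\theta_u)\|\pi\}\le uk,\qquad E\Big\{\tfrac12|x-\theta|^2+\sum_jD_j(x,\theta)\Big\}\le k .$$
\end{lemma}
\begin{proof}
Let $f=-\log\pi$. Applying (F4) in the coordinates $G^{1/2}\theta$ gives
$$0\le\KL\{\law(\theta_u)\|\pi\}\le uk-E\{(1-u)f(\theta)+uf(x)-f(\theta_u)\}.$$
The last integrand is non-negative. Divide by $u$, let $u\to0$, and use Fatou's lemma and the strong convexity of $h$.
\end{proof}
In particular $|m_\nu-m_\pi|^2\le2k$. For an $L$-target, (\ref{eq:coco}) also gives $\sum_j(\sd_\nu g_j-\sd_\pi g_j)^2\le2k$.

\begin{lemma}\label{lem:g}
Under an $L$-target, the vector $g(\theta)=(g_j(\theta))_j$ has Poincar\'e constant $1$.
\end{lemma}
\begin{proof}
Extend $h-\frac12|\cdot|^2$ by $+\infty$ outside $\Omega$ and replace it by a mollified Moreau envelope. Mollify each $\ell_j$ as well. The resulting densities converge to $\pi$ under a common Gaussian bound. So we may assume that the potential is smooth on $\R^d$ with bounded Hessian $H$. The Jacobian $\mathcal J$ of $g$ satisfies $\mathcal J^T\mathcal J=\sum_j(\ell_j'')^2a_ja_j^T/L\preceq H$. Hence $\mathcal JH^{-1}\mathcal J^T\preceq I$, and (F2) applies.
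\end{proof}

The next lemma adapts the matrix Poincar\'e method of Huang \& Tropp (2021).

\begin{lemma}\label{lem:mat}
Let $\xi\in\R^n$ have Poincar\'e constant $\kappa$, let $e_j\in\R^d$ with $|e_j|\le1$, and put $W=\sum_j\xi_j^2e_je_j^T$ and $\Lambda=\|EW\|$. For integers $q\ge2+\log d$,
$$(E\|W\|^{2q})^{1/(2q)}\le4\Lambda+40\kappa q^2 .$$
\end{lemma}
\begin{proof}
Assume $\Lambda>0$. Let $B=(W-2\Lambda I)_+$ and let $\Pi$ be the projection onto its range. Then $E\Pi\preceq EW/(2\Lambda)\preceq I/2$. Since $B^q=\Pi B^q$, the Cauchy--Schwarz inequality gives $\|EB^q\|_F^2\le\frac12E\|B^q\|_F^2$. The Poincar\'e inequality, applied entrywise, therefore gives $E\tr B^{2q}\le2\kappa\sum_jE\|\partial_jB^q\|_F^2$.

Let $\psi(t)=(t-2\Lambda)_+^q$. In an eigenbasis of $W$, each entry of $\partial_j\psi(W)$ is that of $\partial_jW$ times a divided difference of $\psi$ at two eigenvalues $t,t'$. The square of this divided difference is at most $\psi'(t)^2+\psi'(t')^2$. Also $\sum_j(\partial_jW)^2\preceq4W$. Thus
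$$E\tr B^{2q}\le16\kappa q^2\,E\tr\{B^{2q-2}(B+2\Lambda I)\}.$$
By H\"older's inequality, $m=(d^{-1}E\tr B^{2q})^{1/(2q)}$ satisfies $m^2\le16\kappa q^2(m+2\Lambda)$, so $m\le\Lambda+24\kappa q^2$. Finally $\|W\|\le2\Lambda+\|B\|$ and $d^{1/(2q)}\le e^{1/2}$.
\end{proof}

The last lemma is the perceptron covering argument, as in Zhang (2002).

\begin{lemma}\label{lem:net}
For $w\in\R^d$ and $\sigma>0$ there is a sum $\hat w$ of at most $|w|^2/\sigma^2$ vectors from $\{\pm\sigma a_j\}$ such that $|A(w-\hat w)|_\infty\le\sigma$.
\end{lemma}
\begin{proof}
Start from $\hat w=0$. While some $|a_j^T(w-\hat w)|>\sigma$, take the first such $j$ and add $\sigma a_j$ to $\hat w$ with the sign of $a_j^T(w-\hat w)$. Each step lowers $|w-\hat w|^2$ by at least $\sigma^2$.
\end{proof}

\section{Derivation of Result \ref{res:cov}}

As in Lemma~\ref{lem:g}, assume that the potential is smooth on $\R^d$ with bounded Hessian. Make an affine change of variables so that $\pi$ has mean zero and identity covariance. The original covariance was at most $I$, so we still have $|a_j|\le1$. The Hessian satisfies $H\succeq\sum_j\ell_j''a_ja_j^T$. Let $C_P=C\log(2d)\ge1$ be the constant in (F1). We must bound $\|M(\pi)\|$.

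\paragraph{Local fluctuations.} Set $\gamma=4200$ and $Y=\theta+\gamma^{-1/2}Z$, with $Z$ an independent standard normal vector. Then $Y$ has Poincar\'e constant $C_P+1/\gamma$. Given $Y$, the potential has Hessian $H+\gamma I$, so $\Cov(\theta|Y)\preceq I/\gamma$ and $g$ has conditional Poincar\'e constant $1$. For any function $F(\theta)$,
\begin{equation}\label{eq:grad}
|\nabla_YE(F|Y)|^2=\gamma^2|\Cov(\theta,F|Y)|^2\le\gamma\Var(F|Y).
\end{equation}
In particular $E(g|Y)$ is $\gamma^{1/2}$-Lipschitz. Define
$$\xi=g(\theta)-E(g|Y),\qquad W=\sum_j\xi_j^2a_ja_j^T,\qquad\Lambda=\|EW\| .$$
By (\ref{eq:grad}), $\Var g_j\le(2+\gamma C_P)E\xi_j^2$. It therefore suffices to prove that $\Lambda\le C\log^3(2d)$.

For a function $F(\xi)$ we have $\Var(F|Y)\le E(|\nabla F|^2\,|Y)$. Differentiating both the conditional law and the centering gives $|\nabla_YE(F|Y)|^2\le4\gamma E(|\nabla F|^2\,|Y)$. So $\xi$ has Poincar\'e constant $\kappa=5+4\gamma C_P$.

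Choose an integer $q$ with $2+\log d\le q\le C\log(2d)$ and $C_P^{1/2}e^{1-q}\le1/100$. We may assume that $\Lambda\ge40\kappa q^2$, as otherwise we are done. Lemma~\ref{lem:mat} gives $E\|W\|^{2q}\le(5\Lambda)^{2q}$. Since $14>5e$,
\begin{equation}\label{eq:tail}
\{E(\|W\|^2\,1_{\|W\|>14\Lambda})\}^{1/2}\le5\Lambda e^{1-q}.
\end{equation}

\paragraph{A test vector field.} Let $\mu$ be a unit eigenvector of $EW$ with eigenvalue $\Lambda$. By (F5), choose $\psi$ with $-\mathcal L\psi$ within $1/4$ of $\frac34\mu^T\theta$ in $L^2(\pi)$, and put $V=\nabla\psi$. Integration by parts, (F5) and the Poincar\'e inequality give, respectively,
$$\mu^TEV\ge\tfrac12,\qquad E\|\nabla V\|_F^2+E(V^THV)\le1,\qquad E|V|^2\le C_P .$$
We estimate $E(V^TW\mu)$ from both sides. The Poincar\'e inequality for $\xi$ gives
$$E|(W-EW)\mu|^2\le4\kappa\sum_jE\xi_j^2(a_j^T\mu)^2=4\kappa\Lambda,$$
and so
\begin{equation}\label{eq:low}
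E(V^TW\mu)\ge\Lambda/2-2(\kappa C_P\Lambda)^{1/2}.
\end{equation}

For the upper bound let $\chi=\min\{1,(14\Lambda/\|W\|)^{1/2}\}$ and $F_j=\chi\,\xi_j\,a_j^TV$. The quantity $\|W\|^{1/2}$ is a $1$-Lipschitz function of $\xi$. As $\mathcal JH^{-1}\mathcal J^T\preceq I$, it follows that $\|W\|\,\nabla_\theta\chi^TH^{-1}\nabla_\theta\chi\le1$ almost everywhere. Now
$$\nabla_\theta F_j=\chi\,(a_j^TV)\nabla g_j+\chi\,\xi_j\,(\nabla V)a_j+\xi_j\,(a_j^TV)\nabla_\theta\chi,\qquad|\nabla g_j|^2\le\ell_j'' .$$
Apply the Brascamp--Lieb inequality given $Y$. Bound $(H+\gamma I)^{-1}$ by $I/\gamma$ for the first two summands and by $H^{-1}$ for the third. This gives
$$\sum_jE\Var(F_j|Y)\le3E\Big\{\frac{V^THV+14\Lambda\|\nabla V\|_F^2}{\gamma}+|V|^2\Big\}\le\frac{\Lambda}{100}+3C_P .$$
Because $E(\xi_j|Y)=0$,
$$E(\chi V^TW\mu)=\sum_jE\Cov(F_j,\,\xi_ja_j^T\mu\,|Y)\le\{(\Lambda/100+3C_P)\Lambda\}^{1/2}\le\Lambda/10+(3C_P\Lambda)^{1/2}.$$
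By (\ref{eq:tail}) and the choice of $q$, $E\{(1-\chi)V^TW\mu\}\le\Lambda/20$. Comparison with (\ref{eq:low}) gives $\Lambda\le C\kappa C_P$, as required. \qed

\section{Derivation of Result \ref{res:trans}}

For part (b), apply Lemma~\ref{lem:mat} with $\xi_j=g_j(\theta)-g_j(\tth)$, $e_j=G^{-1/2}a_j$, $j\in J$, and $q=\lceil\omega\rceil$. Here $\kappa=2$ and $\Lambda\le2$, so Markov's inequality gives the claim.

For part (a), take the coupling of Lemma~\ref{lem:ot} for this $G$. Write $|v|_G^2=v^TGv$, and let $C_*<\infty$ be the smallest log-Sobolev constant of $G^{1/2}\theta$. By (F3) it suffices to show that $C_*\le8\omega^7$. Absorb the terms outside $J$ into $h$. Let $\mathcal T$ be the family of $L$-targets with the same $\Omega$ and the same terms as $\pi$. Put $G(\rho)=I+M(\rho)$ for $\rho\in\mathcal T$, so that $G=G(\pi)$.

\paragraph{Step 1: shifts of the mean.} Let $\rho\in\mathcal T$, $k=\KL(\nu\|\rho)<\infty$ and $v=m_\nu-m_\rho$. Coercivity, Jensen's inequality and Lemma~\ref{lem:ot} give
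$$\sum_{j:\,|a_j^Tv|>2R}L(a_j^Tv)^2\le4L\sum_jE\{|a_j^T(x-\theta)|-R\}_+^2\le4Rk .$$
Under each member of $\mathcal T$ we have $\Var g_j\le L$. For the remaining $j$ we use the bound on standard deviations that follows Lemma~\ref{lem:ot}. Thus, for all $\rho_1,\rho_2\in\mathcal T$,
\begin{equation}\label{eq:cmp}
v^TM(\rho_1)v\le2v^TM(\rho_2)v+16R^2\KL(\rho_2\|\rho_1)+4Rk .
\end{equation}
For $0\le u\le1$ let $\rho^u\in\mathcal T$ be the exponential tilt of $\rho$ with mean $m_\rho+uv$. It exists because this point is interior to $\Omega$. The function $I(u)=\KL(\rho^u\|\rho)$ is the Cram\'er transform of $\rho$ along the segment. Hence $I(0)=I'(0)=0$, $I''(u)=v^T\Cov_{\rho^u}(\theta)^{-1}v$ and $I(u)\le I(1)\le k$. By (\ref{eq:cmp}) and Result~\ref{res:cov},
$$v^TM(\rho)v\le C\log^4(2d)\,I''(u)+20R^2k .$$
Integrate against $2(1-u)\,du$ and add $|v|^2\le2k$ to get
\begin{equation}\label{eq:shift}
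v^TG(\rho)v\le23R^2\,\KL(\nu\|\rho).
\end{equation}
This says that linear functions are subgaussian. The theorem of OpenAI (2026b) would now give a log-Sobolev inequality. Steps 2 and 3 give a direct argument instead, using the stochastic localization of Eldan (2013).

\paragraph{Step 2: stability of $G$.} In this step and the next, inner products, gradients and Brownian motions refer to $|\cdot|_G$. For a distribution $\nu$ let $\nu_{t,y}(\theta)\propto\nu(\theta)\exp(\langle y,\theta\rangle-\frac t2|\theta|_G^2)$. This is the conditional law of $\theta\sim\nu$ given the path of $y_t=t\theta+B_t$ up to time $t$, when $y_t=y$. We claim that, for $\theta\sim\pi$ and except with negligible probability,
\begin{equation}\label{eq:stable}
G\preceq2G(\pi_{t,y_t})\qquad\mbox{for all }t\le\omega^{-7}.
\end{equation}
Terms with $\Var_\pi g_j<1/n$ contribute at most $I$ to $M(\pi)$. For each other term let $\bar g_j$ be $g_j$ standardized under $\pi$. Consider the functions $F=1+\bar g_j^2$ and $F=1+(1+\bar g_j)^2$. They have means $2$ and $3$, and take values between $1$ and $N^{O(1)}$.

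Write $E_t$ for expectation under $\pi_{t,y_t}$, and stop when some martingale $E_tF$ first moves by $1/10$. Until then every $\bar g_j$ has conditional variance above $1/2$, so the inequality in (\ref{eq:stable}) holds. The filtering equation is $dE_tF=(E_tF)\langle w_t,d\bar B_t\rangle$. Here $\bar B$ is a Brownian motion, and $w_t$ is the change in the mean of $\pi_{t,y_t}$ when it is reweighted by $F$. The reweighting has relative entropy $O(\log N)$. So (\ref{eq:shift}) bounds the rate of quadratic variation by $O(R^2\log N)\le\omega^5$ until stopping. By the exponential martingale inequality, stopping occurs before time $\omega^{-7}$ with probability at most $4n\exp(-\omega^2/200)$. This proves (\ref{eq:stable}).

\paragraph{Step 3: self-improvement of $C_*$.} Suppose that $C_*>8\omega^7$ and put $T=8/C_*$. Fix $\nu$ with $k=\KL(\nu\|\pi)<\infty$. Let $y_t$ and $y_t'$ be the observation processes for $\theta\sim\nu$ and $\theta\sim\pi$, respectively. By the chain rule,
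\begin{equation}\label{eq:chain}
k=\KL\{\law(y_t)\|\law(y_t')\}+Ek_t,\qquad k_t=\KL(\nu_{t,y_t}\|\pi_{t,y_t}).
\end{equation}
Fix $0<t\le T$. The law of $y'_t$ has log-Sobolev constant $t^2C_*+t$. So $y_t$ and $y_t'$ can be coupled with $E|y_t-y_t'|_G^2\le2(t^2C_*+t)k$. Since $\pi_{t,y}$ is $t$-strongly log-concave, its log-Sobolev inequality gives
$$E\,\KL(\pi_{t,y_t}\|\pi_{t,y_t'})\le E|y_t-y_t'|_G^2/(2t)\le9k .$$
Let $v_t$ be the difference between the means of $\nu_{t,y_t}$ and $\pi_{t,y_t}$. When $y'_t$ satisfies (\ref{eq:stable}), inequalities (\ref{eq:cmp}) and (\ref{eq:shift}) give
$$|v_t|_G^2\le2v_t^TG(\pi_{t,y'_t})v_t\le100R^2k_t+32R^2\KL(\pi_{t,y_t}\|\pi_{t,y_t'}).$$
Otherwise $|v_t|_G^2\le N^{O(1)}$. Hence $E|v_t|_G^2\le400R^2k+1$. By Girsanov's theorem,
$$\KL\{\law(y_T)\|\law(y_T')\}\le\tfrac12\int_0^TE|v_t|_G^2\,dt\le(k+1)/2 .$$

Write $d\nu=F^2d\pi$. Conditioning multiplies this density by a constant, and the $\nu_{T,y_T}$ average to $\nu$. The log-Sobolev inequality for $\pi_{T,y}$ therefore gives $Ek_T\le(2/T)E_\pi|\nabla F|_G^2$. By (\ref{eq:chain}) and homogeneity, all $F$ satisfy
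$$\Ent_\pi(F^2)\le(C_*/2)\,E_\pi|\nabla F|_G^2+E_\pi F^2 .$$
By Result~\ref{res:cov} and (F1), $G^{1/2}\theta$ has Poincar\'e constant $C\log^5(2d)\le\omega$. Apply the last display to $F-EF$ and use (F3). This gives $2C_*\le C_*/2+3\omega$, contrary to $C_*>8\omega^7$. \qed

\section{Derivation of Result \ref{res:thin}}

Condition on $\tth$ throughout. Let $q(S|x)$ be the law of independent Poisson counts with means $r_j(x)$, and let $Q(x,S)=\pi(x)q(S|x)$. Define
$$\chi(z)=\phi(z)+\log\{1-\min(z,\eta)\},\qquad
\mathcal E(x,S)=\sum_j\big[S_j\,\chi(z_j(x))-\lambda\{z_j(x)-\eta\}_+\big].$$
Substitution in (\ref{eq:thinned}) shows that $\pi^S(x)\propto Q(x,S)e^{-\mathcal E(x,S)}$.

The derivative $\chi'$ vanishes on $[0,\eta/4]$, lies in $[0,20\eta]$ on $[0,\eta]$, is at least $18\eta$ on $[\eta/2,\eta]$, and equals $1+20\eta$ beyond $\eta$. In particular $\chi(z)\ge4\eta^2+(1+20\eta)(z-\eta)_+$ for $z\ge3\eta/4$. It follows that
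\begin{equation}\label{eq:chi}
(1-\eta)^{-2}\Big(\frac z{1-\eta}-\eta\Big)_+\le\chi(z)\le(z-\eta)_++20\eta z\,1_{z>\eta/4}.
\end{equation}

\paragraph{A uniform lower bound.} We claim that, for every $\theta$ and except with negligible probability over $S\sim q(\cdot|\theta)$,
\begin{equation}\label{eq:major}
\mathcal E(x,S)\ge-\eta\,\Delta(x)^2\qquad\mbox{for all }x\in\Omega .
\end{equation}
Let $t_{\max}=N^{O(1)}$ exceed $1$ and all values of the $z_j$ on $\Omega$. Fix $x$ and $t\in[\eta,t_{\max}]$. Let $\sigma$ be the power of two in $(\omega^6t^{1/2}/16,\ \omega^6t^{1/2}/8]$, so that $\sigma\ge2\omega$. Write $x-\tth=b+w$ with $|Ab|_\infty\le2\omega$ and $|w|=\Delta(x)$. Lemma~\ref{lem:net} gives a point $\hat x=\tth+\hat w$, built from $i\le\Delta(x)^2/\sigma^2$ vectors, with $|A(x-\hat x)|_\infty\le2\sigma$.

By (\ref{eq:coco}), $z_j^{1/2}$ is an $\omega^{-10}$-Lipschitz function of $a_j^Tx$. Hence $|z_j(x)^{1/2}-z_j(\hat x)^{1/2}|\le\eta t^{1/2}/4$. The set $J=\{j:z_j(\hat x)^{1/2}>(1-\eta/4)t^{1/2}\}$ therefore satisfies
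$$\{j:z_j(x)>t\}\subseteq J\subseteq\{j:z_j(x)>(1-\eta)t\}.$$
If $i=0$ then $J$ is empty. For each $i\ge1$ only $N^{O(i)}$ sets $J$ arise as $x$ and $t$ vary. This is because there are $O(\log N)$ values of $\sigma$, at most $(2n)^i$ points $\hat x$ for each, and $n+1$ superlevel sets for each point.

The count $\sum_{j\in J}S_j$ is Poisson with mean at least $(1-\eta)\lambda|J|$. Chernoff's bound with parameter $\eta$ shows that
$$(1-\eta)^2\lambda|J|\le\sum_{j\in J}S_j+2\omega i/\eta$$
fails with probability at most $e^{-2\omega i}$. By a union bound it holds for all these pairs $(J,i)$, except with negligible probability. On that event, for all $x$ and $t$,
$$(1-\eta)^2\lambda\sum_j1_{z_j(x)>t}\le\sum_jS_j1_{z_j(x)>(1-\eta)t}+512\,\omega^{-7}\Delta(x)^2/t .$$
Integrate over $t\in[\eta,t_{\max}]$ and use (\ref{eq:chi}). Since $O(\omega^{-7}\log N)\le\eta$, this proves (\ref{eq:major}).

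\paragraph{A variational comparison.} Draw $S\sim q(\cdot|\theta)$, conditionally independently of $x$. Let $P^+$ and $P$ be the laws of $(\theta^+,S)$ and $(x,S)$. They have the same $S$-marginal. By the Gibbs variational principle, $P^+$ minimizes $\KL(\cdot\|Q)+E\mathcal E$ among laws with that marginal. Thus
$$k^+:=\KL(P^+\|Q)\le\KL(P\|Q)+E\mathcal E(x,S)-E\mathcal E(\theta^+,S).$$
We bound the three terms in turn. The divergence of Poisson$(a)$ from Poisson$(b)$ is at most $(a-b)^2/b$. Since $x\sim\pi$, convexity of relative entropy gives
$$\KL(P\|Q)\le E\,\KL\{q(\cdot|\theta)\|q(\cdot|x)\}\le\frac2\lambda\sum_jE\{r_j(\theta)-r_j(x)\}^2 .$$
Next, $r_j\le\lambda$ and (\ref{eq:chi}) give $E\mathcal E(x,S)\le20\eta\sum_jE\{D_j(x,\tth)1_{z_j(x)>\eta/4}\}$.

Finally, $\mathcal E\ge-N^{O(1)}$ always, so (\ref{eq:major}) gives $-E\mathcal E(\theta^+,S)\le\eta E\Delta(\theta^+)^2+\negl$. In particular $k^+$ is finite. Now $\KL\{\law(\theta^+)\|\pi\}\le k^+$ and $\Delta$ is $1$-Lipschitz, so Lemma~\ref{lem:ot} gives $E\Delta(\theta^+)^2\le2E\Delta(x)^2+4k^+$. Since $4\eta\le\frac12$, the term in $k^+$ can be moved to the left. Averaging over $\tth$ completes the proof. \qed

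\medskip
In applying Result~\ref{res:thin} we use two immediate consequences of the definition of $r_j$:
\begin{equation}\label{eq:r}
\begin{split}
|r_j(\theta)-r_j(x)|&\le|D_j(\theta,\tth)-D_j(x,\tth)|,\\
\{r_j(\theta)-r_j(x)\}^2/\lambda&\le\eta\{D_j(\theta,\tth)+D_j(x,\tth)\}.
\end{split}
\end{equation}

\section{Derivation of Result \ref{res:pair}}

Let $k=\KL\{\law(\theta,\tth)\|\pi\otimes\pi\}$. It is the sum of $\KL\{\law(\tth)\|\pi\}$ and $E\,\KL\{\law(\theta|\tth)\|\pi\}$. Use Result~\ref{res:trans}(a) to couple $\tth$ with $\tilde x\sim\pi$. Use it again, given $\tth$ and conditionally independently of $\tilde x$, to couple $\theta$ with $x\sim\pi$. Then $x$ is independent of $(\tth,\tilde x)$. With $V=\theta-x$, $\tilde V=\tth-\tilde x$ and $B_j=D_j(\theta,x)+D_j(\tth,\tilde x)$,
$$\sum_jEB_j\le k,\qquad E|\tilde V|^2\le2k,\qquad E(V^TGV)\le16\omega^7k .$$
The integrand in Result~\ref{res:thin} is at most $N^{O(1)}$. So we may work on the event that $|A(x-\tilde x)|_\infty\le2\omega$ and that Result~\ref{res:trans}(b) holds for $(x,\tilde x)$. There $\Delta(x)\le|\tilde V|$, which contributes $O(\eta)k$.

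Let $t_j=\max(|a_j^TV|,|a_j^T\tilde V|)$. If $t_j>R$, then $|a_j^T(\theta-\tth)|$ and $|a_j^T(x-\tth)|$ are at most $3t_j$. By (\ref{eq:coco}) and coercivity,
$$D_j(\theta,\tth)+D_j(x,\tth)\le9Lt_j^2\le9RB_j .$$
By (\ref{eq:r}), these terms contribute $O(\eta R)k$.

If $t_j\le R$, then $z_j(x)\le2LR^2/\lambda\le\eta/4$. By (\ref{eq:r}) and monotonicity of $\ell_j'$,
$$|r_j(\theta)-r_j(x)|\le L^{1/2}|a_j^TV|\,\big\{|g_j(\theta)-g_j(x)|+|g_j(x)-g_j(\tilde x)|+|g_j(\tilde x)-g_j(\tth)|\big\}.$$
The sum of the squares is at most $3L(2R^2\sum_jB_j+300\omega^2V^TGV)$. These terms contribute $O(\omega^{-11})k$.

Altogether $E\,\KL\{\law(\theta^+|\tth)\|\pi\}\le k/\omega+\negl$. After the first half of a cycle, the updated copy thus has marginal divergence at most $k/\omega+\negl$, and the joint divergence is at most $2k+\negl$. After the second half, the joint divergence is at most $3k/\omega+\negl$. The initial divergence is $N^{O(1)}$ by tameness. So the final divergence is negligible, and Pinsker's inequality completes the proof. \qed

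\section{Derivation of Result \ref{res:release}}

The first lemma shows that one thinning step carries draws from a penalized target most of the way to a less penalized one. It does not assume coercivity.

\begin{lemma}\label{lem:pred}
Let $\pi$ be a tame $L$-target and $\nu\propto e^{-F}\pi$, with $F$ convex and $N^{O(1)}$-Lipschitz. Suppose that $\KL(\pi\|\nu)\le k$. If $\theta,\tth\sim\nu$ are independent and $\theta^+=\Thin(\pi;\theta,\tth)$, then $\KL\{\law(\theta^+)\|\pi\}\le C\eta k+\negl$.
\end{lemma}
\begin{proof}
Regard $\nu$ as an $L$-target with the terms of $\pi$. Let $\mu=m_\pi-m_\nu$, so that $|\mu|^2\le2k$. Put
$$J=\{j:|a_j^T\mu|\le6\omega\},\qquad U=\{x\in\Omega:|a_j^T(x-m_\nu)|\le7\omega\mbox{ for all }j\in J\}.$$
By (\ref{eq:slab}), conditioning $\nu$ and $\pi$ on the convex body $U$ changes them negligibly in total variation. Call the results $\nu'$ and $\pi'$. Since $|\log(\pi/\nu)|\le N^{O(1)}$, we have $\KL(\pi'\|\nu')\le k+\negl$. The terms in $J$ are vacuously coercive on $U$, because $14\omega\le R$.

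Couple $\theta\sim\nu'$ and $x\sim\pi'$ by Result~\ref{res:trans}(a) for the target $\nu'$, and let $\tth\sim\nu'$ be independent of both. This triple can be modified on an event of negligible probability to have marginals $\nu,\pi,\nu$, with $\tth$ still independent. So it suffices to bound the right side of Result~\ref{res:thin} for it. We may also assume that $A\theta$, $A\tth$ and $Ax$ are within $\omega$ of $Am_\nu$, $Am_\nu$ and $Am_\pi$ in every entry. Then $\Delta(x)\le|\mu|$, which contributes at most $8\eta k$.

For $j\in J$ we have $D_j\le\eta\lambda/4$ on $U\times U$, and
$$D_j(x,\tth)-D_j(\theta,\tth)=D_j(x,\theta)+L^{1/2}\{g_j(\theta)-g_j(\tth)\}\,a_j^T(x-\theta).$$
Use (\ref{eq:r}), the bound $D_j(x,\theta)^2\le\eta\lambda D_j(x,\theta)$ and both parts of Result~\ref{res:trans}. These terms contribute at most $C(\eta+\omega^{-11})k+\negl$.

Now let $j\notin J$, and by symmetry suppose that $a_j^T\mu>6\omega$. Define
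$$\gamma=\ell_j'(a_j^Tm_\nu+\omega)-\ell_j'(a_j^T\theta)\ge0,$$
and define $\tilde\gamma$ likewise from $\tth$. Since $a_j^Tx\ge a_j^Tm_\nu+5\omega$, monotonicity of $\ell_j'$ gives
$$D_j(x,\theta)\ge4\omega\gamma,\qquad D_j(\theta,\tth)\le2\omega(\gamma+\tilde\gamma).$$
Since $\theta$ and $\tth$ have the same law,
$$ED_j(x,\tth)-ED_j(x,\theta)=E\{(\tilde\gamma-\gamma)\,a_j^T(x-m_\pi)\}\le2\omega E\gamma+\negl .$$
Hence $E\{D_j(\theta,\tth)+D_j(x,\tth)\}\le3ED_j(x,\theta)+\negl$. By (\ref{eq:r}), these terms contribute at most $C\eta k+\negl$. Convexity of relative entropy removes the conditioning on $\tth$.
\end{proof}

The second lemma turns a small divergence into a good guess.

\begin{lemma}\label{lem:loc}
If $\pi$ is a tame target and $x\sim\nu$, then $E\,\mathcal K_\pi(Ax)\le2\KL(\nu\|\pi)+2$.
\end{lemma}
\begin{proof}
Write $x-m_\pi=b+w$, where $b$ is the projection of $x-m_\pi$ onto $\{b:|Ab|_\infty\le\omega\}$. Apply Lemma~\ref{lem:net} to $w$ with $\sigma=\omega/2$, and partition $\Omega$ into cells according to the sequence of vectors produced. Two points of one cell satisfy $|A(x-x')|_\infty\le3\omega$. So $\mathcal K_\pi(Ax)\le-\log\pi(\mbox{cell of }x)$.

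The function $x\mapsto|w|$ is $1$-Lipschitz, and its $\pi$-mean is at most $1$ by (\ref{eq:slab}). A sequence of length $i\ge1$ requires $|w|\ge\omega i^{1/2}/2$. By (F2) this has $\pi$-probability at most $e^{-\omega^2i/16}$. Therefore
$$E_\pi\exp\{\mathcal K_\pi(Ax)/2\}\le\sum_{\rm cells}\pi(\mbox{cell})^{1/2}\le1+\sum_{i\ge1}(2n)^ie^{-\omega^2i/32}\le e .$$
The lemma follows from the inequality $E_\nu F\le\KL(\nu\|\pi)+\log E_\pi e^F$.
\end{proof}

We prove Result~\ref{res:release} by induction on $b$. Each penalty adds at most $1/K$ to the Lipschitz constant of $\ell_j'$, so all targets that occur are tame $L$-targets.

If $b=1$, then (F2) gives $|\zeta-Am_\pi|_\infty\le3\omega+(2\omega)^{1/2}\le4\omega$. By (\ref{eq:slab}) the penalty in $\pi[\zeta,5\omega,1/K]$ vanishes except on a set of negligible $\pi$-probability. Result~\ref{res:pair} gives the claim.

Let $b\ge2$. Write $\pi_\tau=e^{-\tau P}\pi/Z_\tau$, where $P(\theta)=\frac12\sum_j(|a_j^T\theta-\zeta_j|-3\omega)_+^2$. Then $Z_\tau$ is non-increasing and $Z_\tau\ge e^{-\mathcal K_\pi(\zeta)}$. Hence
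$$\KL(\pi_{\tau/2}\|\pi_\tau)\le\tfrac\tau2E_{\pi_{\tau/2}}P=-\KL(\pi_{\tau/2}\|\pi)-\log Z_{\tau/2}\le\omega^b .$$
At the final change, $\KL(\pi\|\pi_\tau)\le\tau\sup P\le1$. There are $O(\log N)$ passes through the loop.

By Result~\ref{res:pair}, the first pass starts from an exact pair of draws, up to negligible error. Consider any pass that starts from an exact pair. Lemmas~\ref{lem:pred} and~\ref{lem:loc} show that the new target satisfies $E\,\mathcal K_{\pi_\tau}(A\theta^+)\le C\omega^{b-4}+3$. By Markov's inequality, $\mathcal K_{\pi_\tau}(A\theta^+)\le\omega^{b-1}$ with probability at least $1-4/\omega$. The total variation errors therefore satisfy $\varepsilon_b\le\negl+O(\log N)(4/\omega+\varepsilon_{b-1})$. Since $b=O(1)$, the result follows. \qed

\section{Derivation of Result \ref{res:main}}\label{sec:dmain}

\paragraph{Reduction to a tame target.} The mode of (\ref{eq:post}) has norm at most $N^{c+1}$, and the mean squared distance to the mode is at most $d$. By (F2), restriction to $[-N^{c+2},N^{c+2}]^d$ causes negligible error. Discard zero rows. Rescale each $a_j$ to unit length, and split term $j$ into $\max(1,\lceil L_j|a_j|^2\rceil)$ equal parts, computed before rescaling. This gives a tame $1$-target with at most $N$ terms, to which we apply \Sample.

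\paragraph{The outer cycle.} Its convergence is known (Chen \textit{et al.}, 2022), and Lemma~\ref{lem:ot} gives a short proof. Suppose that the draws from $\rho$ are exact, and that the current point $x$ has divergence $k$ from $\pi$. Take the coupling of Lemma~\ref{lem:ot} with $G=I$ and $u=1-1/(2K)$. The next point has divergence at most that of $Y$ from its stationary law. This is at most the divergence of the pair $(\theta_u,Y)$ from its stationary law, which is at most
$$uk+\tfrac K2E|x-\theta_u|^2\le\{u+K(1-u)^2\}k=\{1-1/(4K)\}k .$$
The initial divergence is $N^{O(1)}$, so $\lceil8K\omega\rceil$ cycles make it negligible.

\paragraph{The draw from $\rho$ when $n\le K/2$.} For a center $\tth$, let $\rho_{\tth}$ be $\rho$ with every term replaced by its tangent at $\tth$. It is a product of truncated normal distributions, with covariance at most $I$. The gradient of the sum of the terms is $(n/K)$-Lipschitz. Hence the map from $\tth$ to the mean of $\rho_{\tth}$ is $\frac12$-Lipschitz. After $\lceil\omega\rceil$ iterations of this map, $\tth$ is within distance $1$ of that mean.

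Propose $x\sim\rho_{\tth}$ and accept with probability $\exp\{-\sum_jD_j(x,\tth)\}$. An accepted proposal has law $\rho$. Since $E\sum_jD_j(x,\tth)\le n/K\le\frac12$, the acceptance probability is at least $e^{-1/2}$. We abandon the run after $\lceil\omega\rceil$ rejections, an event of negligible probability.

\paragraph{The draw from $\rho$ when $n>K/2$.} Suppose that the recursive calls are exact. By Result~\ref{res:release} and (\ref{eq:slab}), each $x_i$ satisfies $|A(x_i-m_\rho)|_\infty\le\omega$ with probability at least $0.9$. By Hoeffding's inequality, $|\zeta-Am_\rho|_\infty\le\omega$ except with negligible probability. Then $\rho[\zeta,3\omega,1/K]$ is within negligible distance of $\rho$, and Result~\ref{res:pair} applies.

\paragraph{Cost and accumulated error.} One call of \Sample\ makes at most $K\omega^3(\log N)^{O(1)}\le K\omega^4$ thinning steps. At most $sn$ coordinates remain after the unused ones are set aside. Apart from recursion, the call therefore costs $O(K\omega^4n)$ term evaluations and $O(K\omega^4sn)$ other operations. This includes the coordinates that its recursive calls set aside.

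Each recursive call has at most $2n\lambda\le n\omega^{22}/K\le nN^{-\delta/4}$ terms, and is made only if $n>K/2$. So the depth is at most $4/\delta$. It follows that all targets in a run that is not abandoned are tame, with uniformly bounded exponents. Also, evaluating a term at any depth takes one original evaluation and $O(1)$ operations. The total work at depth $i\le4/\delta$ is of order
$$(K\omega^4)^{i+1}\,sN(\omega^{22}/K)^i=sNK\omega^{26i+4}\le sN^{1+0.86\delta}.$$
The number of evaluations obeys the same bound without $s$. The top level adds $O(d)$ operations.

In every thinning step $n\lambda\ge\omega^{21}/2$, so $\sum_jS_j>2n\lambda$ has negligible probability. The same is true of $|Z|>N^{c+1}$. Replacing a recursive call by an exact draw changes the output law by at most the error of that call. There are $N^{O(1)}$ calls, so induction on the depth shows that the total error is negligible. For large $N$ it is below $\exp(-N^{\delta^2/400})$. \qed

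\section{Derivation of Result \ref{res:flat}}

Augment the posterior with $Y=\beta+Z$, where $Z\sim N(0,I_p)$. Start from $Y\sim N(0,I_p)$, and alternate draws of $(\beta,u)$ given $Y$ and of $Y$ given $\beta$. The first of these is the posterior under the prior $\beta\sim N(Y,I_p)$.

The marginal posterior of $\beta$ is log-concave, so by (F1) it has Poincar\'e constant $C_P=CB\log(2p)$. As in (\ref{eq:grad}), $\Var\{E(F|Y)\}\le(C_P+1)E\Var(F|Y)$ for every $F(\beta)$. The squared maximal correlation of $\beta$ and $Y$ is thus at most $1-1/(C_P+2)$, and this is the $L^2$ contraction factor of the $Y$-chain.

The ratio of the initial density of $Y$ to its stationary density, at a point $v$, is
$$1/E\exp(v^T\beta-|\beta|^2/2)\le\exp(B/2-v^TE\beta).$$
So the initial $\chi^2$ divergence is at most $e^B$, and the stated number of exact steps gives error at most $\varepsilon/2$.

Under the log-concave stationary law, $|Y|>N^3$ has probability at most $e^{-N^2}$. By the $\chi^2$ bound this event has negligible probability at every step. Outside it, Result~\ref{res:main} applies to $(\beta-Y,u)$ with $c+5$ in place of $c$. For large $N$ the errors of all calls sum to less than $\varepsilon/2$. \qed

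\end{document}
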